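\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\HH{{\mathbb H}}
\def\cO{{\mathcal O}}
\def\cL{{\mathcal L}}
\def\MR{{M_{\R}}}
\def\conv{{\rm conv}}
\def\cov{{\rm cov}}
\def\intr{{\rm int}}
\def\Sing{{\rm Sing}}
\def\Rel{{\rm Rel}}
\def\Sym{{\rm Sym}}
\def\dv{{\rm div}}
\def\me{\widetilde{\alpha}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Dual defect and small degree]{Dual defect and singularities for lattice polytopes of small degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

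\begin{abstract}
Dickenstein and Nill conjectured that the lattice points of an $n$-dimensional lattice polytope of degree $d$ define a dual defective toric variety whenever $n>2d$. We prove this conjecture, with the sharp lower bound $n-2d$ for the defect. More generally, if a hypersurface in the torus has a Newton polytope of degree $d$, then its singular locus has codimension at most $md/(m-1)$ at every point of multiplicity $m\geq 2$. Both statements come from an upper bound for the covering radius of the polytope. As a consequence, only faces of dimension at most $2d$ contribute to the principal $A$-determinant.
\end{abstract}

\maketitle

\section{Introduction}

Fix a lattice $M$ of rank $n\geq 1$ and an $n$-dimensional lattice polytope $\Delta\subset\MR$. Batyrev and Nill \cite{BN07} call the degree $d=\deg(\Delta)$ of its $h^*$-polynomial the {\em degree} of $\Delta$. By Ehrhart reciprocity,
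\[ n+1-d=\min\{k\in\Z_{>0}\,:\,\intr(k\Delta)\cap M\neq\emptyset\}. \]
The leading idea of \cite{BN07} is that $d$ takes over the role of the dimension when $n$ is large. There it is carried out for $d=1$, by showing that circuits of lattice points in the wrong position produce an interior lattice point in a small multiple of $\Delta$. We apply the same principle, for arbitrary $d$, to singular points of Laurent polynomials. It will be convenient to look for lattice points in all translates of all real multiples of $\Delta$ at once.

\begin{definition}
The {\em covering radius} $\cov(\Delta)$ is the least real number $\rho>0$ with $\rho\Delta+M=\MR$ (see \cite{KL88}). Equivalently, it is the least $\rho$ such that every translate of $\rho\Delta$ contains a lattice point.
\end{definition}

\begin{proposition}\label{covdeg}
If $k>0$ and $k\Delta$ has no interior lattice point, then $k\leq\cov(\Delta)$. In particular, $n-\deg(\Delta)\leq\cov(\Delta)$.
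\end{proposition}

\begin{proof}
For $k>\rho:=\cov(\Delta)$, the interior of $k\Delta=\rho\Delta+(k-\rho)\Delta$ contains a translate of $\rho\Delta$, hence a lattice point.
\end{proof}

Let $T\cong(\C^*)^n$ be the torus with character lattice $M$. We denote its coordinates by $x_1,\ldots,x_n$ and put $\theta_i:=x_i\,\partial/\partial x_i$. The singular locus of a Laurent polynomial $f$ is
\[ \Sing(f):=\{p\in T\,:\,f(p)=\theta_1f(p)=\cdots=\theta_nf(p)=0\}. \]
To a non-empty finite set $A\subset M$ we attach its space of affine relations and a family of symmetric tensors:
\[ \Rel(A):=\Big\{t\in\R^A\,:\,\sum_a t_a=0,\ \sum_a t_aa=0\Big\},\qquad q_t:=\sum_a t_a\,a\otimes a. \]
The polynomial $\sum_a t_ap^{-a}x^a$ is singular at $p$ exactly when $t\in\Rel(A)\otimes\C$. In this case $q_t$ is its Hessian at $p$ with respect to $\theta_1,\ldots,\theta_n$.

\begin{definition}
Suppose that $A$ affinely spans $\MR$, and let $\C^A$ be the space of Laurent polynomials with support in $A$. Consider the smooth irreducible variety
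\[ W_A:=\{(p,f)\in T\times\C^A\,:\,p\in\Sing(f)\}\cong T\times(\Rel(A)\otimes\C) \]
and its projection $\psi:W_A\to\C^A$. The {\em dual defect} $\delta(A)$ is the dimension of a general non-empty fibre of $\psi$. The set $A$ is {\em dual defective} if $\delta(A)>0$.
\end{definition}

\begin{remark}
The closure of $\psi(W_A)$ is the affine cone over the dual variety of the toric variety $X_A\subset\PP^{|A|-1}$, and it has codimension $\delta(A)+1$. So $A$ is dual defective precisely when the $A$-discriminant of \cite{GKZ94} equals $1$.
\end{remark}

We need the following standard facts.

\begin{proposition}\label{hess}
Let $A$ affinely span $\MR$.
\begin{enumerate}
\item If $(p,f)\in W_A$, then $\dim_p\Sing(f)\geq\delta(A)$.
\item If $\delta(A)=0$, then $q_t$ has rank $n$ for some $t\in\Rel(A)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) is the theorem on fibre dimensions, applied to $\psi$. If $\delta(A)=0$, then $d\psi$ is injective at a general point $(p,f)$ by generic smoothness. Its kernel there is the kernel of the Hessian of $f$ at $p$. Hence the polynomial $\det q_t$ is not identically zero on $\Rel(A)\otimes\C$, and so it is not identically zero on $\Rel(A)$.
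\end{proof}

Our subject is the following conjecture \cite[Conj.~4.1]{DN10}.

\begin{conjecture}[Dickenstein, Nill]\label{conj}
If $n>2\deg(\Delta)$, then $\Delta\cap M$ is dual defective.
\end{conjecture}

We prove it in the sharp form $\delta(\Delta\cap M)\geq n-2\deg(\Delta)$, with no assumption on $\Delta$ (see Corollary \ref{defect}).

\section{Main theorem on singular points}

We begin with the examples that dictate the bound.

\begin{definition}
For integers $m\geq2$ and $0\leq s<n$, and a basis $e_1,\ldots,e_n$ of $M$, put
\[ \Sigma_{m,s}:=\conv(0,me_1,\ldots,me_{n-s},e_{n-s+1},\ldots,e_n). \]
For $m=2$ and $s=n-2$ this is the exceptional simplex of \cite{BN07}.
\end{definition}

\begin{proposition}\label{example}
Some polynomial with support in $\Sigma_{m,s}$ has a singular locus of dimension $s$ consisting of points of multiplicity $m$. Moreover,
\[ \cov(\Sigma_{m,s})=s+\frac{n-s}{m},\qquad \deg(\Sigma_{m,s})=\Big\lceil\frac{m-1}{m}\,(n-s)\Big\rceil. \]
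\end{proposition}

\begin{proof}
Take $(x_1-1)^m+\cdots+(x_{n-s}-1)^m$. Put $\rho:=s+(n-s)/m$. The simplex $\rho\Sigma_{m,s}$ contains the cube $[0,1]^n$. On the other hand, for $0<\varepsilon<1$, the simplex $k\Sigma_{m,s}$ meets $(1-\varepsilon,\ldots,1-\varepsilon)+M$ only if $k\geq(1-\varepsilon)\rho$. This gives the covering radius. Finally, $k\Sigma_{m,s}$ has an interior lattice point exactly when $k>\rho$, so the degree is $n-\lfloor\rho\rfloor$.
\end{proof}

These simplices are extremal:

\begin{theorem}[Main Theorem]\label{main}
Let $\Delta$ be an $n$-dimensional lattice polytope of degree $d$, and let $f\neq0$ be a Laurent polynomial with support in $\Delta$. Suppose that $f$ has multiplicity at least $m\geq2$ at a point $p\in T$, and put $s:=\dim_p\Sing(f)$. Then
\[ \cov(\Delta)\leq s+\frac{n-s}{m}. \]
In particular,
\[ n-s\leq\frac{m}{m-1}\,d\leq 2d. \]
\end{theorem}

The second assertion follows from the first by \ref{covdeg}.

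Conjecture \ref{conj} was proved for smooth polytopes in \cite{DN10}, where the defect is also computed using Di Rocco's classification \cite{DR06}. For $d=1$ it can be read off from \cite[Thm.~2.5]{BN07}. For arbitrary polytopes, the decomposition theorem of Haase, Nill and Payne \cite{HNP09} yields dual defectivity when $n>d^2+19d-4$. Di Rocco, Haase, Nill and Paffenholz \cite{DHNP13} proved a weaker version of the conjecture, under a stronger hypothesis on the $\Q$-codegree. Combinatorial criteria for dual defectivity, which do not involve the degree, are given in \cite{CC07,DFS07,Est18,For19,FI21}.

\smallskip

Our first step is a reduction to isolated singular points. It is a form of the Cayley trick of \cite{GKZ94}. Let $S_s\subset\R^s$ denote the standard simplex.

\begin{lemma}[Product-Lemma]\label{product}
In the situation of Theorem \ref{main}, there is a Laurent polynomial $F$ in $n+s$ variables, with support in $\Delta\times S_s$, that has an isolated singular point. In suitable analytic coordinates centered at this point,
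\[ F=f_0(w_1,\ldots,w_{n-s})+z_1z_1'+\cdots+z_sz_s', \]
where $f_0$ has an isolated singularity of multiplicity at least $m$. Furthermore, $\cov(\Delta)\leq\cov(\Delta\times S_s)$.
\end{lemma}

\begin{proof}
The monomials in $\Delta$ define an immersion of $T$ into projective space with finite fibres. Hence the polynomials with support in $\Delta$ that vanish at $p$ have finitely many common zeros in $T$, and their differentials span the cotangent space at $p$. Choose general such polynomials $z_1,\ldots,z_s$, and complete them to local coordinates $(z,w)$ at $p$.

Near $p$, the submanifold $\{z=0\}$ meets $\Sing(f)$ only in $p$. By Bertini's theorem it meets the smooth part of $\{f=0\}$ transversally. So $f_0(w):=f(0,w)$ has an isolated singularity, of multiplicity at least $m$.

Write $f=f_0+\sum_i z_ih_i$. The $h_i$ vanish at $p$, because $f$ is singular there. The polynomial
\[ F(x,y):=f(x)+\sum_{i=1}^s(y_i-1)\,z_i(x) \]
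has support in $\Delta\times S_s$. At $(p,1,\ldots,1)$ it takes the required form, with $z_i':=y_i-1+h_i$. The last assertion follows by projecting to $\MR$.
\end{proof}

We now prove Theorem \ref{main} in two parts. The case $m=2$ is elementary and suffices for Conjecture \ref{conj}. The general case uses Hodge ideals.

\section{Double points and circuits}

For $a\in M$ put $\bar a:=(a,1)\in M\oplus\Z$. For a non-empty finite set $A\subset M$, let $V(A)$ be the real span of the $\bar a$ with $a\in A$. Let $V_0(A)\subset V(A)$ be the span of their differences, so that $\dim A:=\dim\conv(A)=\dim V_0(A)$. For $t\in\Rel(A)$ and $a_0\in A$ one has
\[ q_t=\sum_at_a\,\bar a\otimes\bar a=\sum_at_a\,(a-a_0)\otimes(a-a_0)\in\Sym^2V_0(A). \]

\begin{definition}
We call $A$ {\em non-defective} if $q_t$ has rank $\dim A$ for some $t\in\Rel(A)$.
\end{definition}

\begin{remark}\label{coloop}
Let $A$ be non-defective with $\dim A\geq1$. Then no coordinate $t_a$ vanishes identically on $\Rel(A)$. Otherwise $A\setminus\{a\}$ would have smaller dimension than $A$, and every $q_t$ would lie in $\Sym^2V_0(A\setminus\{a\})$.
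\end{remark}

Adding a multiple of a relation does not change a linear combination of the $\bar a$, but it moves the fractional parts $\{\,\cdot\,\}$ of the coefficients. The next lemma measures what can be gained in this way. Sums of this kind go back to Landau's work on ratios of factorials \cite{Lan00}.

\begin{lemma}[Rotation-Lemma]\label{rotation}
Let $t_1,\ldots,t_l$ be non-zero integers and let $\beta_1,\ldots,\beta_l\in\R$. Put $\varphi(z):=\sum_i\{\beta_i+zt_i\}$ for $z\in\R$.
\begin{enumerate}
\item One has $\inf\varphi\leq l/2$.
\item If $t_1+\cdots+t_l\neq0$, then $\inf\varphi\leq(l-1)/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a non-zero integer $t$ and any $\beta\in\R$, we have $\int_0^1\{\beta+zt\}\,dz=1/2$. So $\varphi$ has mean value $l/2$ on $[0,1]$, which proves (1).

The function $\varphi-\inf\varphi$ is non-negative, so it is at least its own fractional part. This fractional part equals $\{\gamma+z\sum_it_i\}$ for a constant $\gamma$. If $\sum_it_i\neq0$, integration gives $l/2-\inf\varphi\geq1/2$.
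\end{proof}

A non-defective set can be taken apart into circuits in such a way that part (2) applies at every step but the last. This is a version of Esterov's theorem on iterated circuits \cite{Est18}. We include a proof, which follows Forsg{\aa}rd \cite{For19} in comparing the degree of $\det q_t$ with the number of points.

\begin{lemma}[Deletion-Lemma]\label{deletion}
Let $A$ be non-defective with $r:=\dim\Rel(A)\geq2$. Then there are a non-empty proper subset $S\subset A$ and an integral relation $t^1\in\Rel(A)$ such that:
\begin{enumerate}
\item $t^1_a\neq0$ for all $a\in S$, and $\sum_{a\in S}t^1_a\neq0$;
\item $A':=A\setminus S$ is non-defective, with
\[ \dim\Rel(A')=r-1,\qquad \dim A'=\dim A-(|S|-1). \]
\end{enumerate}
\end{lemma}

\begin{proof}
By \ref{coloop}, the coordinates $t_a$ are non-zero linear forms on $\Rel(A)$. Divide $A$ into classes, putting two points in the same class if their forms are proportional. There are at least two classes, since $r\geq2$. For each class $S$, let $\ell_S$ be one of its forms.

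Let $Q(t)$ be the determinant of $q_t$ in a basis of $V_0(A)$. This is a non-zero homogeneous polynomial on $\Rel(A)$ of degree $\dim A<|A|=\sum_S|S|$. Hence there is a class $S$ such that $\ell_S^{|S|}$ does not divide $Q$.

Put $A':=A\setminus S$. Then $\Rel(A')=\ker\ell_S$ has dimension $r-1$. Therefore
\[ U:=V(A)/V(A')\cong V_0(A)/V_0(A') \]
has dimension $(|A|-r)-(|A'|-r+1)=|S|-1$. Choose an integral $t^1\in\Rel(A)$ with $\ell_S(t^1)\neq0$, so that $t^1_a\neq 0$ for all $a\in S$. The images $[a]\in U$ of the $\bar a$ with $a\in S$ span $U$. So up to a scalar their only linear relation is $\sum_{a\in S}t^1_a[a]=0$.

Take a basis of $V_0(A)$ that extends a basis of $V_0(A')$. For $t^0\in\Rel(A')$, the matrix of $q_{t^0+\varepsilon t^1}$ has the block form
\[ \begin{pmatrix}q_{t^0}+O(\varepsilon)&O(\varepsilon)\\ O(\varepsilon)&\varepsilon\,q''\end{pmatrix},\qquad q'':=\sum_{a\in S}t^1_a\,[a]\otimes[a], \]
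where $q_{t^0}$ is regarded as an element of $\Sym^2V_0(A')$. Dividing the last $|S|-1$ rows by $\varepsilon$, we find
\[ Q(t^0+\varepsilon t^1)=\varepsilon^{|S|-1}\big(\det q_{t^0}\cdot\det q''+O(\varepsilon)\big). \]
By the choice of $S$, there is a $t^0$ with $\det q_{t^0}\cdot\det q''\neq0$. In particular $A'$ is non-defective.

Suppose that $\sum_{a\in S}t^1_a=0$. Then some linear form on $U$ takes the value $1$ on every $[a]$ with $a\in S$. Its contraction with $q''$ is $\sum_{a\in S}t^1_a[a]=0$, which contradicts $\det q''\neq0$.
\end{proof}

\begin{lemma}[Covering-Lemma]\label{covering}
Let $A$ be non-defective of dimension $k\geq1$, and let $\varepsilon>0$. Then every $v\in V(A)$ is congruent modulo $M\oplus\Z$ to a vector $\sum_{a\in A}\lambda_a\bar a$ with
\[ \lambda_a\geq0\quad\text{for all }a,\qquad \sum_a\lambda_a<\frac k2+1+\varepsilon. \]
\end{lemma}

\begin{proof}
We use induction on $r=\dim\Rel(A)\geq1$. Write $v=\sum_a\beta_a\bar a$. Then also $v=\sum_a(\beta_a+zt_a)\bar a$ for all $z\in\R$ and $t\in\Rel(A)$.

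If $r=1$, then $|A|=k+2$, and by \ref{coloop} there is an integral relation $t$ without zero entries. Put $\lambda_a:=\{\beta_a+zt_a\}$, with $z$ chosen by part (1) of the Rotation-Lemma.

If $r\geq2$, take $S$, $t^1$ and $A'$ from the Deletion-Lemma. By part (2) of the Rotation-Lemma there is a $z$ such that the numbers $\lambda_a:=\{\beta_a+zt^1_a\}$, $a\in S$, have sum less than $(|S|-1+\varepsilon)/2$. Then $v-\sum_{a\in S}\lambda_a\bar a$ is congruent to a vector $v'\in V(A')$. Since $A'$ has a non-zero relation, $\dim A'\geq1$. Apply the induction hypothesis to $A'$, $v'$ and $\varepsilon/2$. The sum of all coefficients is then less than
\[ \frac{|S|-1+\varepsilon}{2}+\frac{k-(|S|-1)}{2}+1+\frac\varepsilon2=\frac k2+1+\varepsilon. \qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $m=2$]
We must show that $\cov(\Delta)\leq(n+s)/2$. By the Product-Lemma we may replace $\Delta$ by $\Delta\times S_s$, and so assume $s=0$. Then $A:=\Delta\cap M$ is non-defective by \ref{hess}.

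Let $\rho>n/2$ and $c\in\MR$. By the Covering-Lemma, $(c,\rho)$ is congruent modulo $M\oplus\Z$ to a non-negative combination of the $\bar a$ whose last coordinate $\rho'$ is less than $\rho+1$. Hence the integer $\rho-\rho'$ is non-negative. Adding $(\rho-\rho')\bar a_0$ for some $a_0\in A$, we obtain a point of $\rho\Delta\times\{\rho\}$ congruent to $(c,\rho)$. Thus $c\in\rho\Delta+M$, and $\cov(\Delta)\leq n/2$.
\end{proof}

\section{Points of higher multiplicity}

For a singular point $p$ of $f$, let $\me_p(f)$ be the {\em minimal exponent}: the negative of the largest root of $b_{f,p}(\sigma)/(\sigma+1)$, where $b_{f,p}$ is the local Bernstein--Sato polynomial. At all other points we put $\me_p(f)=\infty$. This is an analytic invariant of the germ. We use two known properties.
\begin{itemize}
\item[(E1)] A germ in $l$ variables of multiplicity at least $m\geq2$ has $\me\leq l/m$ \cite[Thm.~E]{MP20}.
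\item[(E2)] Adding a non-degenerate quadratic form in $2s$ new variables increases $\me$ by $s$. This is a case of the Thom--Sebastiani theorem \cite{Sai94}.
\end{itemize}
The Main Theorem will follow from a more precise statement.

\begin{theorem}\label{exponent}
Let $f$ have support in $\Delta$, and let $p$ be an isolated point of $\Sing(f)$. Then $\cov(\Delta)\leq\me_p(f)$.
\end{theorem}

Musta\c{t}\u{a} and Popa \cite{MP19a} showed how a vanishing theorem for Hodge ideals makes an isolated singular point produce a section of an adjoint bundle. Dutta \cite{Dut20} proved such vanishing theorems on smooth toric varieties. We follow this method, but use forms with logarithmic poles along the toric boundary, twisted by a general character. This allows $\Delta$ to be arbitrary.

Let $N_\C$ be the span of $\theta_1,\ldots,\theta_n$. Suppose that $Y$ is smooth and birational to $T$, and that $E\subset Y$ is a simple normal crossing divisor outside of which all $x_i$ are invertible. For a line bundle $\cL$ on $Y$ and $k\geq0$, define a complex $K_k(Y,E,\cL)$ whose term in degree $-j$, for $0\leq j\leq k$, is
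\[ \Omega_Y^{n-j}(\log E)\otimes\cL\otimes\Sym^{k-j}N_\C, \]
with differential $\eta\otimes\xi\mapsto\sum_i(\frac{dx_i}{x_i}\wedge\eta)\otimes\theta_i\xi$.

\begin{theorem}[Musta\c{t}\u{a}, Popa]\label{MP}
Let $W\subseteq T$ be an open set on which $Z:=\dv(f)$ is reduced, and let $\alpha\in(0,1]$ be rational. Let $I_k\subseteq\cO_W$ be the Hodge ideals of $\alpha Z$. The sheaves $F_k:=I_k\cdot\omega_W(kZ)$, with $F_{-1}:=0$, form an increasing sequence, and:
\begin{enumerate}
\item $I_k$ is the unit ideal at $p\in W$ if and only if $k+\alpha\leq\me_p(f)$.
\item Let $\pi:Y\to W$ be a log resolution of $Z$ that is an isomorphism over $W\setminus Z$, and put $K:=K_k(Y,(\pi^*Z)_{\rm red},\cO_Y(-\lceil\alpha\pi^*Z\rceil))$. Then
\[ R^0\pi_*K\cong F_k/F_{k-1},\qquad R^i\pi_*K=0\quad(i\neq0). \]
Where $\pi$ is an isomorphism, this identification sends $\omega\otimes\theta_{i_1}\cdots\theta_{i_k}$ to the class of $f^\alpha\big((f^{-\alpha}\omega)\cdot\theta_{i_1}\cdots\theta_{i_k}\big)$. Here vector fields act on top forms from the right, by minus the Lie derivative.
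\end{enumerate}
\end{theorem}

Part (1) is \cite[Cor.~C]{MP20}. Part (2) is \cite[Thm.~8.1]{MP19b}, after passing to the graded pieces of the filtered complex considered there. We also need the following vanishing theorem \cite[\S6]{EV92}.

\begin{theorem}[Esnault, Viehweg]\label{EV}
Let $Y$ be a smooth projective variety of dimension $n$, and let $E=\sum E_j$ be a simple normal crossing divisor with affine complement. Let $\cL$ be a line bundle with $\cL^{-e}\cong\cO_Y(\sum a_jE_j)$, where $0<a_j<e$ for all $j$. Then $H^b(Y,\Omega^a_Y(\log E)\otimes\cL)=0$ for $a+b\neq n$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{exponent}]
The Newton polytope of $f$ has dimension $n$, since otherwise $\Sing(f)$ would be invariant under a subtorus of positive dimension. Shrinking $\Delta$ can only increase the covering radius, so we assume that $\Delta$ is the Newton polytope. If $n=1$ and $p$ is a root of multiplicity $m$, then $\Delta$ has length at least $m$, and $\cov(\Delta)\leq1/m=\me_p(f)$. From now on $n\geq2$.

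\smallskip
{\em Step 1. The twist.} Let $X$ be a smooth projective toric variety whose fan refines the normal fan of $\Delta$. Let $B_i$ be its boundary divisors, $v_i$ the corresponding primitive vectors, and $b_i:=\min_{u\in\Delta}\langle u,v_i\rangle$. Then $\dv(f)=D+\sum b_iB_i$, where $D$ is the closure of the divisor $Z$ of $f$ on $T$. The divisor $D$ is nef and big.

Choose a projective log resolution $\pi:Y\to X$ of $D+\sum B_i$ that is an isomorphism over $T\setminus\Sing(f)$. Let $E$ be the reduced preimage of $D+\sum B_i$. Its complement $T\setminus Z$ is affine.

For $c\in M_\Q$ and rational $\alpha\in(0,1)$, consider on $Y$ the $\Q$-divisor
\[ \Gamma:=-\dv(x^c)-\alpha\,\dv(f)\sim_\Q0, \]
where $\dv(x^c)$ is defined by linearity in $c$. It is supported on $E$. The coefficient of each component of $E$ in $\Gamma$ is a non-zero linear function of $(c,\alpha)$. Indeed, if all monomials have order $0$ along the component, then its image meets $T$, hence lies in $D$, and so $f$ has positive order along it. Therefore the pairs $(c,\alpha)$ for which none of these coefficients is an integer are dense in $\MR\times(0,1)$.

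Fix such a pair and an integer $k\geq0$ with $k+\alpha>\me_p(f)$. We shall show that
\begin{equation}\label{goal}
\big(c+(k+\alpha)\Delta\big)\cap M\neq\emptyset.
\end{equation}
The set of $(c,\rho)$ with $(c+\rho\Delta)\cap M\neq\emptyset$ is closed, so this proves the theorem.

Put $\cL:=\cO_Y(\lfloor\Gamma\rfloor)$ and $K:=K_k(Y,E,\cL)$. For sufficiently divisible $e$ we have $\cL^{-e}\cong\cO_Y(e(\Gamma-\lfloor\Gamma\rfloor))$, so \ref{EV} applies. It shows that the term of $K$ in degree $-j$ has no cohomology in degree $j+1$. Hence
\begin{equation}\label{vanish}
\HH^1(Y,K)=0.
\end{equation}

{\em Step 2. Lattice points as sections.} Let $\Gamma_B:=-\sum_i(\langle c,v_i\rangle+\alpha b_i)B_i$, so that $\pi_*\Gamma=\Gamma_B-\alpha D$. For $j\geq0$ define sheaves of rational $n$-forms
\[ \Lambda_j:=\omega_X(\lceil\Gamma_B\rceil+jD),\qquad \Lambda'_j:=\omega_Y(\lceil\Gamma\rceil+j\pi^*D), \]
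and put $\Lambda_{-1}:=0$, $\Lambda'_{-1}:=0$. Note that $\pi_*\Lambda'_j\subseteq\Lambda_j$, and that $\Lambda'_0=\omega_Y(E)\otimes\cL$ because $\lceil\Gamma\rceil=\lfloor\Gamma\rfloor+E$.

The global sections of $\Lambda_j$ are the forms $gf^{-j}\frac{dx_1}{x_1}\wedge\cdots\wedge\frac{dx_n}{x_n}$, where $g$ is a Laurent polynomial whose order along each $B_i$ exceeds $\langle c,v_i\rangle+(j+\alpha)b_i$. This means that $g$ has support in the interior of $c+(j+\alpha)\Delta$. So \eqref{goal} follows once we know that $H^0(X,\Lambda_k)\neq0$.

We have $\Gamma_B+jD\sim_\Q(j+\alpha)D$ and $\Gamma+j\pi^*D\sim_\Q j\pi^*D$. The Kawamata--Viehweg vanishing theorem and its relative version \cite[\S9.1]{Laz04} therefore give, for all $j\geq-1$,
\begin{equation}\label{KV}
H^1(X,\Lambda_j)=0,\qquad R^i\pi_*\Lambda'_j=0\quad(i>0).
\end{equation}
Thus it suffices to prove that $H^0(X,\Lambda_k/\Lambda_{k-1})\neq0$.

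\smallskip
{\em Step 3. A comparison map.} Each $\theta_if$ has support in $\Delta$, so $\theta_if/f$ is a section of $\cO_X(D)$. Hence
\[ \omega\otimes\theta_{i_1}\cdots\theta_{i_k}\longmapsto\frac{\theta_{i_1}f}{f}\cdots\frac{\theta_{i_k}f}{f}\,\omega \]
defines a map $K^0\to\Lambda'_k$. It sends the differential of $\eta\otimes\theta_{i_1}\cdots\theta_{i_{k-1}}\in K^{-1}$ to
\[ \frac{\theta_{i_1}f}{f}\cdots\frac{\theta_{i_{k-1}}f}{f}\;\frac{df}{f}\wedge\eta. \]
This lies in $\Lambda'_{k-1}$, because $df/f$ is a logarithmic form on $(Y,E)$. We get a map of complexes $K\to\Lambda'_k/\Lambda'_{k-1}$. By \eqref{KV} it induces a morphism in the derived category
\[ \Phi:R\pi_*K\longrightarrow\pi_*\Lambda'_k/\pi_*\Lambda'_{k-1}\longrightarrow\Lambda_k/\Lambda_{k-1}. \]

{\em Step 4. The map near $p$.} Let $W\subset T$ be an open set with $W\cap\Sing(f)=\{p\}$. Since $n\geq2$, the divisor $Z$ is reduced on $W$. Over $W$ we have $\cL=\cO_Y(-\lceil\alpha\pi^*Z\rceil)$ and $\Lambda_j=\omega_W(jZ)$. By \ref{MP}(2), the restriction of $\Phi$ to $W$ is a map of sheaves $F_k/F_{k-1}\to\Lambda_k/\Lambda_{k-1}$.

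Let $\iota$ be the map between the same sheaves induced by the inclusions $F_j\subseteq\Lambda_j$. On $W\setminus\{p\}$, where $\pi$ is an isomorphism, taking the term of highest pole order in the formula of \ref{MP}(2) gives
\[ \iota=\alpha(\alpha+1)\cdots(\alpha+k-1)\,\Phi. \]
This identity extends to $W$, because the target is locally isomorphic to $\cO_W$ or $\cO_Z$, and so has no non-zero section supported at $p$.

By \ref{MP}(1), the map $\iota$ is an isomorphism on $W\setminus\{p\}$. Its cokernel is locally $\cO_W/I_0$ if $k=0$, and $\cO_W/(I_k+(f))$ if $k\geq1$. Since $k+\alpha>\me_p(f)$, this cokernel is non-zero at $p$.

\smallskip
{\em Step 5. Conclusion.} Let $G$ be the cone of $\Phi$. By Step 4, the cohomology sheaves of $G|_W$ are supported at $p$, and the one in degree $0$ is non-zero. Hence $\HH^0(W,G)\neq0$. The Mayer--Vietoris sequence for $X=W\cup(X\setminus\{p\})$ shows that this space is a direct summand of $\HH^0(X,G)$. Now \eqref{vanish} and the exact sequence
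\[ H^0(X,\Lambda_k/\Lambda_{k-1})\longrightarrow\HH^0(X,G)\longrightarrow\HH^1(Y,K) \]
give $H^0(X,\Lambda_k/\Lambda_{k-1})\neq0$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for arbitrary $m$]
Apply Theorem \ref{exponent} to the polynomial $F$ of the Product-Lemma. By (E2) and (E1),
\[ \cov(\Delta)\leq\cov(\Delta\times S_s)\leq\me(F)=\me(f_0)+s\leq\frac{n-s}{m}+s. \qedhere\]
\end{proof}

\section{Dual defect and $A$-determinant}

The first application is the conjecture of Dickenstein and Nill. It uses only the case $m=2$, as does Proposition \ref{faces} below.

\begin{corollary}\label{defect}
Let $\Delta$ be an $n$-dimensional lattice polytope of degree $d$, and let $A\subseteq\Delta\cap M$ affinely span $\MR$. Then
\[ \delta(A)\geq n-2d. \]
In particular, Conjecture \ref{conj} holds. Equality occurs for every pair $(n,d)$ with $n\geq2d$.
\end{corollary}

\begin{proof}
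If $\Rel(A)=0$, then $\delta(A)=n$. Otherwise a general $f\in\psi(W_A)$ is non-zero, and $\Sing(f)$ has dimension $\delta(A)$. Theorem \ref{main} gives $n-\delta(A)\leq2d$.

For $d=0$, equality holds for the standard simplex. For $d\geq1$, let $A$ consist of all lattice points of $\Sigma_{2,n-2d}$. By \ref{example} this simplex has degree $d$, and by \ref{example} and \ref{hess}(1) we have $\delta(A)\leq n-2d$.
\end{proof}

The converse of Conjecture \ref{conj} holds for smooth polytopes but fails in general, by an example in \cite[Sect.~4]{DN10}. We do not classify the cases of equality in \ref{defect}.

For a face $\Theta$ of $\Delta$, including $\Delta$ itself, let $f_\Theta$ be the sum of the terms of $f$ with exponents in $\Theta$. Recall that $f$ is {\em non-degenerate} with respect to $\Delta$ if $\Sing(f_\Theta)=\emptyset$ for all non-empty faces $\Theta$.

\begin{proposition}\label{faces}
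Let $\deg(\Delta)=d$ and $A:=\Delta\cap M$.
\begin{enumerate}
\item A polynomial $f\in\C^A$ is non-degenerate as soon as $\Sing(f_\Theta)=\emptyset$ for all non-empty faces $\Theta$ of dimension at most $2d$.
\item Up to a constant, the principal $A$-determinant is a product of powers of the $(A\cap\Theta)$-discriminants of the faces $\Theta$ of dimension at most $2d$.
\end{enumerate}
\end{proposition}

\begin{proof}
Every face has degree at most $d$, by Stanley's monotonicity theorem \cite{Sta93} (see \cite[Cor.~1.8]{BN07}).

(1) Let $\Theta$ be a minimal face with $\Sing(f_\Theta)\neq\emptyset$. We must show that $\dim\Theta\leq2d$, and may assume $\dim\Theta\geq1$. After a translation, we regard $f_\Theta$ as a Laurent polynomial in $\dim\Theta$ variables. Then $f_\Theta$ and its logarithmic derivatives $\theta_if_\Theta$ are sections of the ample line bundle on the projective toric variety of $\Theta$. A common zero in the orbit of a proper face $\Theta'$ would give a singular point of $f_{\Theta'}$. So their common zero set is projective and lies in the open orbit, hence is finite. In particular $f_\Theta\neq0$. Theorem \ref{main} with $s=0$ gives $\dim\Theta\leq2\deg(\Theta)\leq2d$.

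(2) By \cite[Ch.~10, Thm.~1.2]{GKZ94}, the principal $A$-determinant is, up to a constant, a product of powers of the discriminants of all faces. By \ref{defect}, those with $\dim\Theta>2d$ equal $1$.
\end{proof}

For Lawrence prisms, which have $d\leq1$, this agrees with the formula in \cite[Prop.~5.3]{BN07}. The three groups of factors there belong to vertices, edges and two-dimensional faces.

Finally, multiples without interior lattice points restrict the type of an isolated singular point.

\begin{corollary}
Let $f$ have support in $\Delta$, and let $p$ be an isolated point of $\Sing(f)$. If $k\geq1$ and $k\Delta$ has no interior lattice point, then $\me_p(f)\geq k$, and $f$ has multiplicity at most $n/k$ at $p$. If $k\geq2$, then $p$ is a rational singularity of $\{f=0\}$.
\end{corollary}

\begin{proof}
Combine \ref{covdeg}, \ref{exponent} and (E1). By a theorem of Saito \cite{Sai93}, a hypersurface singularity is rational if and only if $\me_p(f)>1$.
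\end{proof}

\end{document}
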